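\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\epsilon}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Domain Wall Diffusion and Magnetization Reversal in a Long Interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a bistable Ginzburg--Landau field with free ends, driven by weak spatiotemporal noise, on an interval whose length grows as the noise weakens. We prove an asymptotic formula for its relaxation rate, prefactor included. It holds for every length that is large compared with the logarithm of the inverse noise strength, and on the infinite line. The Kramers prefactor is replaced by one that depends on the noise strength. Beyond the equilibrium spacing of domain walls, the activation barrier doubles and the prefactor becomes $48/\pi$.
\end{abstract}

\maketitle

A bistable field exposed to weak noise stays for long periods near one stable state, and only rarely switches to the other. How the switching rate depends on the size of the sample is a basic question for nanomagnets and other extended systems. Its simplest setting is the overdamped quartic Ginzburg--Landau (Allen--Cahn) equation in one dimension.

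Maier and Stein~\cite{MS} studied this equation on an interval $[0,L]$. They obtained the barrier and the Kramers prefactor as functions of $L$, and found that the prefactor diverges where the transition state bifurcates. Berglund and Gentz~\cite{BG} resolved the divergence. They, and independently Barret~\cite{Barret}, proved the Kramers formula for the mean transition time, and Brooks and Di~Ges\`u~\cite{BDG} have proved it for the spectral gap. All of these results hold $L$ fixed as the noise strength $\eps$ tends to zero. The joint limit $\eps\to0$, $L\to\infty$ is explicitly left aside in the most recent of them.

This restriction matters. On a long interval the transition state is a domain wall, and the top of the barrier is flat up to terms exponentially small in $L$. Once $L$ exceeds a multiple of $\ln(1/\eps)$, the wall should cross by diffusion. Rolland, Bouchet, and Simonnet~\cite{RBS} argued from a random walk model, supported by simulations, that the prefactor then becomes a power of $L$. On the infinite line there is a phenomenological theory of walls that nucleate in pairs, diffuse, and annihilate~\cite{BC,HL}, as in Glauber's Ising chain~\cite{Glauber}. It predicts an activation energy of two walls. Rigorous work has established the Brownian motion of a single wall~\cite{wall} and the equilibrium statistics of walls~\cite{OWW,BBD}, but to our knowledge no sharp rate.

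In this Letter, we derive the relaxation rate rigorously from the field equation, with Neumann boundary conditions, whenever $L\gg\ln(1/\eps)$. One formula covers reversal by a single diffusing wall, the thermodynamic limit, and the crossover between them. It confirms the wall picture and fixes its constants.

The proof uses no saddle point expansion. The slowest mode can be taken to be an increasing function of the field, an idea used by Nacu~\cite{Nacu} for Glauber dynamics. A censoring inequality of Peres--Winkler type~\cite{PW} then controls this mode locally, uniformly in $L$. We slide a wall through the interval and bound the change of the mode along the way. Thermal fluctuations in the path of the wall enter with a favorable sign, so they need not be estimated.

\medskip
{\em Model and Main Result.}---The field evolves on $[0,L]$ by
\begin{equation}\label{spde}
\dot\phi=\phi''-W'(\phi)+\sqrt{2\eps}\,\xi(x,t),\qquad W(\phi)=(1-\phi^2)^2/4,
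\end{equation}
with $\phi'(0)=\phi'(L)=0$ and unit space-time white noise $\xi$. Thus $\eps$ is the temperature, which is half the noise strength of Ref.~\cite{MS}. The semigroup $P_t$ is reversible for the Gibbs measure $\mu\propto e^{-{\cal H}/\eps}$, where ${\cal H}=\int[(\phi')^2/2+W(\phi)]\,dx$. We write $\mu(g)$ for a mean, $\nabla g=\delta g/\delta\phi$, and $\langle\cdot,\cdot\rangle$ for the $L^2(dx)$ product. The relaxation rate is the spectral gap
\begin{equation}\label{gap}
\lambda=\inf_g\ \eps\,\mu(\|\nabla g\|^2)/{\rm Var}_\mu\,g .
\end{equation}
By $L=\infty$ we mean the Gibbs measure on the whole line, with $g$ ranging over smooth local functions.

A wall centered at $z$ is $m_z(y)=m(y-z)$, where $m(y)=\tanh(y/\sqrt2)$. Its energy is $\sigma=\int(m')^2=2\sqrt2/3$, and its diffusion constant is $D=\eps/\sigma$. Let $E_n$ and $\psi_n$ be the eigenvalues and normalized eigenfunctions of the transfer Hamiltonian $-(\eps^2/2)\partial_a^2+W(a)$~\cite{SSF}. It is known~\cite{semi} that $E_0=O(\eps)$, that $(E_2-E_0)/\eps\to\sqrt2$, and that the inverse correlation length is
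\begin{equation}\label{kappa}
\kappa\equiv\frac{E_1-E_0}{\eps}=[1+o(1)]\left(\frac{32\sqrt2}{\pi\eps}\right)^{1/2}e^{-\sigma/\eps}.
\end{equation}

Our result is the following. {\em Let $L=L(\eps)\in(0,\infty]$ be any length with $L/\ln(1/\eps)\to\infty$. Then as $\eps\to0$,}
\begin{equation}\label{main}
\lambda=[1+o(1)]\,D\,(\kappa^2+q^2),\qquad q\tan(qL/2)=\kappa,\quad 0<q<\pi/L,
\end{equation}
{\em with $q=0$ if $L=\infty$.} In the two extreme regimes, this reads
\begin{equation}\label{limits}
\lambda\sim\frac{12}{L}\left(\frac{\sqrt2\,\eps}{\pi}\right)^{1/2}e^{-\sigma/\eps}\quad(\kappa L\to0),\qquad\qquad
\lambda\sim\frac{48}{\pi}\,e^{-2\sigma/\eps}\quad(\kappa L\to\infty).
\end{equation}

Let $K$ be the operator on $L^2[0,L]$ with kernel $e^{-\kappa|x-y|}$. Its top eigenfunction is $\chi_0=\cos q(x-L/2)$, with eigenvalue $\|K\|=2\kappa/(\kappa^2+q^2)$. So for finite $L$, we must show that
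\begin{equation}\label{goal}
\theta\|K\|\to2,\qquad\text{where }\theta\equiv\lambda/(D\kappa).
\end{equation}
We take $L$ finite until the end of the proof.

We use three standard facts. ``Increasing'' refers to the pointwise order on fields, which the dynamics preserves, and distances between measures are in total variation.

(a) For $t>0$, $P_t$ maps $L^2(\mu)$ continuously into bounded $C^1$ functions with bounded gradient, and its spectrum is discrete. Solutions with the same boundary data, started at $\phi$ and $\tilde\phi$, have laws within $C\|\phi-\tilde\phi\|/\sqrt\eps$ after unit time~\cite{reg}.

(b) Increasing functions are positively correlated under $\mu$. This FKG inequality persists if $\mu$ is reweighted by on-site potentials or confined between barriers~\cite{FKG}. In particular, raising the barriers raises the mean of an increasing function.

(c) Let $P^B_t$ be the dynamics with the field frozen outside a subinterval $B$. For bounded increasing $g$ and $\tilde g$,
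\begin{equation}\label{censor}
\mu(g\,P_t\tilde g)\le\mu(g\,P^B_t\tilde g).
\end{equation}
On a lattice, the $s$-derivative of $\mu(P_s^Bg\cdot P_{t-s}\tilde g)$ is a sum, over sites outside $B$, of means of products of nonnegative derivatives. This gives (\ref{censor}), which passes to the continuum limit~\cite{Funaki83}.

Throughout, $\ell=\eps^{-9/8}$, and $k$ is a small parameter that is sent to zero after $\eps$. Positive constants $c,C$ are independent of $\eps$, $L$, and $k$, unless they carry a subscript $k$. The symbol $\eta$ denotes any error with $\lim_{k\to0}\limsup_{\eps\to0}|\eta|=0$. The symbol $O(\eps^\infty)$ means smaller than every power of $\eps$.

\medskip
{\em Equilibrium Statistics.}---The Gibbs measure $\PP$ on the line is the stationary diffusion $d\phi=b(\phi)\,dx+\sqrt\eps\,dB_x$, with $x$ as time. Its drift is $b=\eps\psi_0'/\psi_0$ and its marginal is $\pi=\psi_0^2$. Put $d(a)=(1-|a|)^2(|a|+2)/(3\sqrt2)$, so that $|d'|=\sqrt{2W}$ and $d(0)=\sigma/2$.

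For $a\ge0$, let $g=b-(1-a^2)/\sqrt2$ and $\vartheta=\psi_0e^{-d/\eps}$. The Riccati equation for $b$ gives $(g\vartheta)'=(\sqrt2a-2E_0/\eps)\vartheta$. Now $\psi_0$ is convex where $W>E_0$. It is therefore monotone on either side of an interval of width $O(\sqrt\eps)$ about $1$, on which it varies by a bounded factor. Integrating from $0$ if $a\le1$, and from $\infty$ if $a\ge1$, yields
\begin{equation}\label{drift}
b(a)=(1-a^2)/\sqrt2+O(\sqrt\eps+e^{-ca/\eps}).
\end{equation}
Hence $Y\equiv(\max\psi_0)/\psi_0$ satisfies $\eps\ln Y\to d$ and $d/2-C\eps\le\eps\ln Y\le2d+C\eps$. It follows that $\pi(Y^{3/2})\le C$. Also, by Schilder's theorem, $\PP$ obeys a large deviation principle on any fixed interval $[\alpha,\beta]$, with rate $d(\phi(\alpha))+{\cal H}+d(\phi(\beta))$.

Next we need a mixing estimate. The generator of the diffusion maps $Y$ to $-(W-E_0)Y/\eps$, and $W\ge c(d+d^{4/3})$. By Jensen's inequality, $h(x)=\eps\ln\PP_a(Y(\phi(x)))$ obeys $h'\le-c(h+h^{4/3})+C\eps$, where $a$ is the starting point. So $\PP_a(Y(\phi(x)))\le C$ for $x\ge C\ln(1/\eps)$, uniformly in $a$.

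Let $p_x$ be the transition density, and let $s=\psi_1/\psi_0$, taken positive for $a>0$. Since $W\ge0$, the terms with $n\ge2$ in the eigenfunction expansion of $p_x/\pi$ sum to at most $Ce^{-x}Y(a)Y(a')$ for $x\ge1$. Applying the bound on $Y$ in both variables gives, uniformly in $a$ and $a'$,
\begin{equation}\label{mix}
p_x(a,a')/\pi(a')=1+e^{-\kappa x}s(a)s(a')+O(e^{\ell_0-x}),\qquad x\ge\ell_0\equiv C\ln(1/\eps).
\end{equation}
The even function $|s|$ has Dirichlet form $\kappa$, and the spectral gap for even functions exceeds $1$. So $1-\kappa\le\pi(|s|)\le1$. Now use $s(a)=e^{\kappa x}\PP_a(s(\phi(x)))$ with $x=2/\eps$, and apply (\ref{mix}) to $|s|$. From $a\ge0.9$, the diffusion is exponentially unlikely to reach zero by then, so
\begin{equation}\label{s}
|s|\le1+C\kappa/\eps,\qquad s(a)\ge1-e^{-c/\eps}\quad(a\ge0.9).
\end{equation}

The Neumann measure has density proportional to $Y(\phi(0))Y(\phi(L))$ with respect to $\PP$, with normalization $[1+o(1)]\pi(Y)^2$. Therefore
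\begin{equation}\label{compare}
\mu\ge c\,Y(\phi(0))\,\PP,\qquad \mu(E)\le C\,\PP(E)^{1/3},\qquad d\mu/d\PP=1+O(e^{\ell_0-x})\ \text{ on }[x,L-x].
\end{equation}
Since $Y$ is even, (\ref{mix}) also holds under $\mu$, with $\pi$ replaced by another even probability measure. Consider any interval of length $O(\ell)$. By large deviations, $|\phi|$ stays there within any fixed distance of $1$, except with exponentially small $\mu$-probability. It stays below $5$ except with probability $\kappa^6$.

By (\ref{mix}), $\PP(\phi(0)<0<\phi(\ell))=[1+o(1)]\kappa\ell/4$. By the sign symmetry, a zero in $[0,\ell]$ is exactly four times as likely. Conditional on such a zero, the field has the following shape.

{\em (W) There is a random $Z$ such that, except with probability $O(\eps^\infty)$, $\phi$ is within $\eps^{2/5}$ of one of the four equally likely profiles $\pm m_Z$, $\pm|m_Z|$ on $[-10\ell,10\ell]$. The supremum there of the deviation, divided by $\sqrt\eps\,(1+|y-Z|)$, is tight.}

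To see this, let $Z$ be the first zero in $[0,\ell]$. By (\ref{drift}), the mean exit time from $(-\sqrt\eps,\sqrt\eps)$ is at most $C\sqrt\eps$ from every starting point. The exit time after $Z$ thus has an exponential tail on that scale. Suppose the exit is upward, at $Z'$. The diffusion returns to $\sqrt\eps/2$ before reaching $1/2$ with probability $O(e^{-c/\sqrt\eps})$. As long as $\sqrt\eps/2\le\phi\le2$, the deviation $\zeta=\phi-m_{Z'}$ obeys
\[
d\zeta=-2^{-1/2}(\phi+m_{Z'})\,\zeta\,dx+O(\sqrt\eps)\,dx+\sqrt\eps\,dB_x .
\]
This equation is damped, so $\zeta/\sqrt\eps$ has uniform Gaussian tails on unit intervals. The same argument applies backward from the last zero in $[0,\ell]$, which lies between $Z$ and $Z'$. This proves (W).

\medskip
{\em The Variational Bound.}---Let $\Phi(a)=\max(-1,\min(1,a/k))$, and define
\[
\bar\phi_x=\int_{|y-x|\le1/k}m'(y-x)\,\phi(y)\,dy,\qquad G_\chi=\int\chi(x)\,\Phi(\bar\phi_x)\,dx .
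\]
For $\chi\ge0$, $G_\chi$ is odd and increasing, with
\[
\nabla G_\chi(y)=k^{-1}\int_{|x-y|\le1/k}\chi(x)\,1_{\{|\bar\phi_x|<k\}}\,m'(y-x)\,dx .
\]
Suppose that $|\phi-m_z|\le k^8(1+|y-z|)$. Near $z$, the condition $|\bar\phi_x|<k$ then selects an interval of length $(1+\eta)2k/\sigma$. If $\chi=1$ there, this interval contributes $(2/\sigma)m_z'$ to $\nabla G_\chi$, up to an error $\eta$ in both $L^\infty$ and $L^2$.

The profiles $\pm|m_Z|$ contribute nothing when $k$ is small. Fields without a zero are also negligible. Indeed, if $\phi\ge0$ and $|\bar\phi_0|\le k$, then $\int_{-1}^1\phi\le Ck$. So $\phi\le Ck$ at some point of $[-1,-\frac12]$ and at some point of $[\frac12,1]$. The large deviation cost is at least $\sigma-Ck$ outside these points, and at least $\frac14-Ck$ between them. The probability is therefore exponentially smaller than $\kappa$.

Walls have density $\kappa/2$, so averaging over $y\in[0,\ell]$ and using (W) gives $\PP([\nabla G_1(y)]^2)\le(1+\eta)2\kappa/\sigma$. Take $\chi=\chi_0$ on $[2\ell_0,L-2\ell_0]$, and zero elsewhere. By (\ref{mix})--(\ref{compare}),
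\[
\eps\,\mu(\|\nabla G_\chi\|^2)\le(1+\eta)\,2D\kappa\,\|\chi\|^2,\qquad
\mu(G_\chi^2)\ge[1-o(1)]\langle\chi,K\chi\rangle-C\ell_0\|\chi\|^2 .
\]
Since $\|K\|\ge c\min(L,1/\kappa)\gg\ell_0$, we obtain half of (\ref{goal}):
\begin{equation}\label{upper}
\theta\|K\|\le2+\eta,\qquad\text{and in particular}\qquad\theta\le C(\kappa+1/L).
\end{equation}

\medskip
{\em The Slow Mode.}---Indicators of increasing events span a dense subspace of $L^2(\mu)$. One of them, $g$, therefore has a nonzero component in the eigenspace of $\lambda$. This component is $\lim_{t\to\infty}e^{\lambda t}P_t(g-\mu(g))$, which is increasing. Subtracting its image under $\phi\mapsto-\phi$ gives an odd increasing eigenfunction $f$. Put
\[
v=\nabla f\ge0,\qquad u(x)=\mu(f\mid\phi(x)>0),\qquad M=\max_xu(x).
\]
The eigenvalue equation is
\begin{equation}\label{eig}
\mu(\langle v,\nabla g\rangle)=(\theta\kappa/\sigma)\,\mu(fg).
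\end{equation}
For a closed interval $I$, let $F_I$ be the conditional mean of $f$ given the field on $I$. It is odd and increasing. Let $M_I=\sup|F_I|$. We claim that, with $\tau=e^{-c/\eps}$ and $c$ small,
\begin{equation}\label{local}
M_I\le(1+C\sqrt\tau)\,u(x)\qquad\text{whenever }x\in I\text{ and }|I|\le R\equiv\tau^{-1/2}.
\end{equation}

The proof rests on a relaxation property. Let $|B|\le2\ell$. Suppose that two laws $\nu,\nu'$ give probability $1-O(\tau)$ to $\{\phi\ge0.9\text{ on }B\}$, and that their marginals outside $B$, boundary values included, agree up to $O(\tau)$. Then $\nu P^B_\ell$ and $\nu'P^B_\ell$ agree up to $O(\tau)$.

To prove this, use the same exterior and the same noise for both solutions. Except with probability $O(\tau)$, the stochastic convolution of $\partial_x^2-1$ stays below $0.01$ in modulus until time $\ell$. After it is subtracted, the constant $0.85$ is a subsolution, so both fields stay above $0.84$. Their difference then obeys $\dot w=w''-Vw$ with $V\ge1+w^2$. So $|w|\le Ce^{-t}$ for $t\ge1$, whatever the initial data. Fact (a), applied over the last unit of time, finishes the argument.

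Now fix $x\in(0,L)$ and $\beta\ge x$. Let $I_i=[x-i\ell,\beta]\cap[0,L]$ and $M_i=M_{I_i}$. For $i\ge1$ with $I_i\ne I_{i-1}$, take
\[
B=[x-(i+1)\ell,\,x-(i-1)\ell]\cap[0,L],\qquad \nu=\mu(\,\cdot\mid\phi\ge h\text{ on }I_i).
\]
Let $\nu'$ have the marginal of $\nu$ on $I_{i-1}$, and the conditional law of $\mu$ elsewhere. It is invariant under $P^B_\ell$.

By FKG, both laws dominate $\mu$ conditioned to be positive at the right end of $B$. By (\ref{mix}) and (\ref{s}), their exteriors agree up to $O(\tau)$ when $h\ge1$. So the relaxation property applies. The density of $\nu$ is increasing, and those of $\nu P^B_\ell$ and $\nu'$ depend only on the field on $I_{i+1}$. Hence (\ref{censor}) gives
\[
e^{-\lambda\ell}\,\nu(f)\le\nu P_\ell^B(f)\le M_{i-1}+C\tau M_{i+1}.
\]
As $h\to\infty$, $\nu(f)\to M_i$. Also $\lambda\ell\le\tau$, by (\ref{upper}). So $M_{i+1}\le2M_i$ implies $M_i\le(1+C\tau)M_{i-1}$.

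The sequence $M_i$ is eventually constant, so downward induction proves the last inequality for all $i\ge1$. Treating the right end of the interval in the same way gives $M_I\le(1+C\tau)^{|I|/\ell+2}M_{\{x\}}$.

Finally, take $B=[x-\ell,x+\ell]\cap[0,L]$, $\nu=\mu(\cdot\mid\phi(x)\ge h)$, and $\nu'=\mu(\cdot\mid\phi(x)>0)$. The law $\nu'$ is invariant up to $O(\tau)$, since the sign of $\phi(x)$ persists with probability $1-O(\tau)$. So $e^{-\lambda\ell}M_{\{x\}}\le u(x)+C\tau M_B$. This proves (\ref{local}), which extends to $x=0,L$ by continuity.

Thus $u$ varies by $o(M)$ over distances up to $R$. Moreover, $f$ may be treated as bounded by $2M$ under any measure whose density depends on the field in an interval of length $R$. Two further consequences are
\begin{equation}\label{vbounds}
\mu(v(y))\le C\theta\kappa M,\qquad\qquad \eps\,\mu\Big(\int_I|\nabla F_I|^2\Big)\le4\lambda M^2\quad(|I|\le R).
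\end{equation}
The first is (\ref{eig}) with $g$ linear, and it shows that $M>0$. For the second, (\ref{censor}) gives $\mu(F_IP_t^IF_I)\ge e^{-\lambda t}\mu(F_I^2)$, and we let $t\to0$.

\medskip
{\em Sliding a Wall.}---Cut $[0,L]$ into blocks at the points $x_j=\min(j\ell,L)$, $0\le j\le n$, where $n=\lceil L/\ell\rceil$. Block $j$ is $[x_j,x_{j+1}]$. It has length $L_j$ and window $J_j=[x_j-\ell,x_j+2\ell]\cap[0,L]$. Call it interior if it is farther than $20\ell$ from both ends. Write $u_j=u(x_j)$.

Let $z$ lie in block $j$, and let $J=J_j$. In the first and last blocks, we also allow $z$ to lie up to $\ell_0$ outside $[0,L]$. Put $\delta=k^8$, $\zeta=\phi-m_z$, and $r(y)=\min(\delta\max(y,0),4)$. Define a tube and a pinning energy by
\begin{gather*}
T_z=\{-\delta-r(z-y)\le\zeta(y)\le\delta+r(y-z)\ \text{ for all }y\in J\},\\
U_z=\frac k2\int_Jm_z'\zeta^2\,dy+\frac1{2k^4}\sum_{y\in J\cap\{0,L\}}m_z'(y)\,\zeta(y)^2 .
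\end{gather*}
Far from the wall, the tube confines $|\phi|$ to about $[1-\delta,5+\delta]$. Let $A_z=1_{T_z}e^{-U_z/\eps}$. The measure $\Pi_z=\Pi_{z,J}\equiv A_z\mu/\mu(A_z)$ describes a wall at $z$.

We first estimate its normalization. Let $c_0=\int(m')^3$ and $w=(2\pi\eps/kc_0)^{1/2}$. Then for every field,
\begin{equation}\label{mass}
\begin{array}{lll}
\mu(A_z)\ge(1-\eta)w\kappa/4,\quad&\int A_z\,dz\le(1+\eta)w\quad&\text{on }3\ell_0\le z\le L-3\ell_0;\\[2pt]
\mu(A_z)\ge c_kw\kappa,&\int A_z\,dz\le Cw&\text{on }1\le z\le L-1;\\[2pt]
\mu(A_z)\ge\kappa e^{c/\eps}&&\text{otherwise.}
\end{array}
\end{equation}
The integrals run over the part of the block in the stated range.

For the upper bounds, note that a field in $T_z$ has zeros only within $O(\delta)$ of $z$. So $A_z\ne0$ only on a set of diameter $O(\delta)$. On this set, the weight $m_z'$ may be frozen at the cost of a factor $1+O(\delta)$. The second $z$-derivative of $\int m'\zeta^2$ is then at least $2c_0-\eta$ in the first range, and at least $c_0$ in the second. Gaussian integration gives both bounds.

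For the first lower bound, let $\bar A_z$ be $A_z$ with $J$ replaced by $[z-\ell_0,z+\ell_0]$. By stationarity, $\PP(\bar A_z)$ is $\ell^{-1}$ times the mean of $\int_0^\ell\bar A_z\,dz$. Restrict this mean to the profile $m_Z$ in (W), which has probability about $\kappa\ell/4$. There,
\[
\Big(\int m_z'\zeta^2\Big)^{1/2}\le[1+o(1)]\sqrt{c_0}\,|z-Z|+N\sqrt\eps
\]
for $z$ near $Z$, with $N$ tight. So the integral is at least $(1-C\sqrt kN-o(1))w$, and $\PP(\bar A_z)\ge(1-\eta)w\kappa/4$.

To pass to $\mu$, truncate the two boundary weights $Y$ at a large constant. They decouple from $\bar A_z$ by (\ref{mix}), and the loss is small because $\pi(Y^{3/2})\le C$. Restoring the rest of the tube costs $O(\eps^\infty)\kappa$, by (W). The rest of $U_z$ is $o(\eps)$.

The second lower bound follows by the same averaging, using $\mu\ge c\PP$. The endpoint terms of $U_z$ are at most $C_kN^2\eps$. The third is the large deviation lower bound, with the first inequality of (\ref{compare}). For $z\le1$, the cost is the energy of $m_z$ on $[0,\infty)$, which is at most $\sigma-c$.

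Now we move the wall to the left, keeping $J$ fixed. Let
\[
e_z=(1+k)m_z'+k^3\omega,\qquad \omega(y)={\rm sech}\,\delta(y-z)+e^{-y/2}+e^{-(L-y)/2}.
\]
Each exponential is included only if $J$ contains the corresponding end of $[0,L]$. At any other end of $J$, $e_z$ is $O(e^{-\delta\ell})$, and we cut it off smoothly within unit distance outside $J$. We claim that
\begin{equation}\label{slide}
\limsup_{h\downarrow0}h^{-1}\,[\Pi_{z-h}(f)-\Pi_z(f)]\le\Pi_z(\langle v,e_z\rangle)+\kappa^3M .
\end{equation}

Substitute $\phi\to\phi+he_z$ in $\Pi_{z-h}(f)$. The slopes of both barriers are smaller than $e_z$, so the shifted tube lies below $T_z$ for small $h$. By FKG, replacing it by $T_z$ can only raise the mean. With the tube fixed, we differentiate at $h=0$. The result is $\Pi_z(\langle v,e_z\rangle)-\eps^{-1}{\rm Cov}_{\Pi_z}(f,\Theta)$, where
\[
\Theta=\partial_h\big[{\cal H}(\phi+he_z)+U_{z-h}(\phi+he_z)\big]_{h=0}.
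\]
On $J$, the gradient of $\Theta$ has density
\[
-e_z''+W''(\phi)\,e_z+k\,[m_z'(e_z-m_z')+m_z''\zeta].
\]
In the tube, $W''(\phi)\ge W''(m_z)-6\delta$ and $|m_z''\zeta|\le C\delta\omega$. Also $m'''=W''(m)m'$, $W''(m)=2-3\sqrt2\,m'$, and $\omega''\le\omega/4$. So the density is at least
\[
\tfrac34k^3\omega-C\delta\omega+\big[k^3\omega\,(1-3\sqrt2\,m_z')+k^2(m_z')^2\big].
\]
This is positive for small $k$, since the bracket has negative discriminant as a quadratic in $m_z'$.

If $0\in J$, the gradient also has a point mass at $0$, namely
\[
-e_z'+k^{-4}[m_z'(e_z-m_z')+m_z''\zeta]\ \ge\ k^3/3+(k^{-1}-2\sqrt2)\,m_z'-Ck^4\ >\ 0 .
\]
The same holds at $L$. Outside $J$, we have $W''\ge-1$. Hence $\Theta$ becomes increasing on $T_z$ when we add a linear functional with coefficients $O(e^{-\delta\ell})$, supported in the cutoff region. By FKG, the covariance of the sum with $f$ is nonnegative. The added functional contributes less than $\kappa^3M$, by (\ref{local}) and (\ref{mass}), since $\ell\gg1/\eps$. This proves (\ref{slide}).

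Since $\Pi_z(f)$ is continuous in $z$, we may integrate (\ref{slide}). Consider the part of block $j$ that lies in $[3\ell_0,L-3\ell_0]$. Let $\chi$ be the indicator of its unit neighborhood, and let $E$ be the union of its tubes. On $T_z$, we have $e_z\le(\sigma/2)\nabla G_\chi+\eta$.

The events $E$ and $-E$ are disjoint, and $\langle v,\nabla G_\chi\rangle$ is even and nonnegative. So $E$ carries at most half of its mean. By (\ref{eig}), (\ref{vbounds}), and (\ref{mass}),
\begin{equation}\label{cost}
\int\Pi_z(\langle v,e_z\rangle)\,dz\ \le\ \frac4\kappa\cdot\frac\sigma2\cdot\frac12\cdot\frac{\theta\kappa}{\sigma}\,\mu(fG_\chi)+\eta\theta|J_j|M\ \le\ \theta L_ju_j+\eta\theta|J_j|M .
\end{equation}
The last step uses that $\Phi(\bar\phi_x)={\rm sgn}\,\phi(x)$ with probability $1-o(1)$.

The remaining values of $z$ lie within $3\ell_0$ of an end. By (\ref{vbounds}) and the last two lines of (\ref{mass}), they contribute at most $C_k\ell_0\theta M$. This is $o(M)$, because $L\gg\ell_0$.

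\medskip
{\em Droplet Collapse.}---When the wall reaches $z=x_j$, with $0<j<n$, its window must be changed from $J_j$ to $J_{j-1}$. This step produces the $\kappa^2$ in (\ref{main}). Let $Q=\Pi_{z,J_j\cap J_{j-1}}$.

On the segment $[z+\ell,z+2\ell]$, the pinning energy and the upper barrier affect the measure by only $O(\kappa^3)$. Up to this error, $\Pi_{z,J_j}$ is $Q$ conditioned on an increasing event, namely $\phi\ge m_z-\delta$ on the segment. Likewise, $\Pi_{z,J_{j-1}}$ is $Q$ conditioned on a decreasing event. By FKG,
\[
\Pi_{z,J_{j-1}}(f)\le\Pi_{z,J_j}(f)+C\kappa^3M .
\]

For interior blocks we need more. Put
\[
\nu^+=Q(\,\cdot\mid\phi(z+2\ell)<0),\qquad\nu^-=Q(\,\cdot\mid\phi(z-2\ell)>0).
\]
By (\ref{mix}), (\ref{s}), and $\ell\gg1/\eps$, each conditioning event has probability at least $p=[1-o(1)]\kappa\ell/2$. The increasing event above implies $\phi(z+2\ell)>0$. So by FKG, the mean of $f$ given that event is at least
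\[
Q(f\mid\phi(z+2\ell)>0)\ge Q(f)+p\,[Q(f)-\nu^+(f)].
\]
Combining this with its mirror image gives
\begin{equation}\label{window}
\Pi_{z,J_{j-1}}(f)\le\Pi_{z,J_j}(f)-p\,[\nu^-(f)-\nu^+(f)]+C\kappa^3M .
\end{equation}

The measure $\nu^+$ describes a positive droplet in the negative phase. We show that $f$ hardly notices it. Let $I$ be any interval of length at most $R$ that contains $[z-4\ell,z+4\ell]$. Then
\begin{equation}\label{droplet}
\nu^+(f)\le-u_j+o(M)+\Delta_j,\qquad \Delta_j^2=e^{[2\sigma+o(1)]/\eps}\,\mu\Big(\int_{z-4\ell}^{z+4\ell}|\nabla F_I|^2\Big).
\end{equation}
By symmetry, we will also have $\nu^-(f)\ge u_j-o(M)-\Delta_j$.

The density of $\nu^+$ is at most $\eps^{-C}\kappa^{-2}$. It forces one zero near $z$ and another in $[z+\ell,z+2\ell]$. By (\ref{mix}), events on opposite sides of a gap of length $\ell/4$ are independent up to a bounded factor. So (W) applies to each zero in turn. Except with $\nu^+$-probability $O(\eps^\infty)$, the field on $[z-4\ell,z+4\ell]$ is thus within $2\eps^{2/5}$ of a droplet $\varphi=\min(m_{z_1},-m_{z_2})$ with $z_1,z_2\in\eps\mathbb Z$. Split $\nu^+$ into $\eps^{-C}$ pieces according to $(z_1,z_2)$.

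In each piece, keep $\zeta=\phi-\varphi$ fixed and decrease $z_2$ to $z_1-\ell$, so that the droplet collapses. We cut $\varphi$ off to $-1$ at the ends of $[z-4\ell,z+4\ell]$, which changes it by $O(e^{-\ell})$. Initially ${\cal H}[\varphi]=2\sigma+o(1)$, and ${\cal H}[\varphi]\le2\sigma+o(1)$ throughout. At the end, ${\cal H}[\varphi]=o(1)$. The Cameron--Martin exponent is
\[
{\cal H}[\varphi+\zeta]-{\cal H}[-1+\zeta]={\cal H}[\varphi]+\int\varphi'\,d\zeta+\int\Big\{W'(\varphi)\zeta+\tfrac12[W''(\varphi)-2]\zeta^2+(\varphi+1)\zeta^3\Big\}dy .
\]
The terms involving $\zeta$ are $O(\eps^{2/5}+\ell\eps^{6/5})=o(1)$. So the density of the transported piece, relative to $\mu$, never exceeds $e^{({\cal H}[\varphi]+o(1))/\eps}$. By Cauchy--Schwarz, the total change in the mean of $F_I$ is at most $\Delta_j$.

The final measure has density at most $e^{o(1)/\eps}$, and is supported on $\{\phi(z)<0\}$. The function $F_I+M_I$ is nonnegative. Its $\mu$-mean on this event is $M_I-u_j\le C\sqrt\tau M$, by (\ref{local}). So its mean under the final measure is $o(M)$, which proves (\ref{droplet}).

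The errors $\Delta_j$ are small on average. Suppose $\kappa L\ge\eps$, so that $\lambda\le C\kappa^2$ by (\ref{upper}). Group the blocks into stretches of length about $R/2$, and use one interval $I$ for each stretch. By (\ref{vbounds}), $\sum\Delta_j^2\le e^{o(1)/\eps}M^2$ over a stretch. Hence $\sum\ell\Delta_j=o(RM)$ there. If instead $\kappa L<\eps$, we replace $\Delta_j$ by the trivial bound $CM$. In either case, uniformly in $x$,
\begin{equation}\label{average}
\sum_je^{-\kappa|x-x_j|/2}\,\kappa\ell\,\Delta_j=o(M).
\end{equation}

\medskip
{\em The Rate.}---Let $a_j=\Pi_{x_j,J_j}(f)$ for $j<n$, and $a_n=\Pi_{L,J_{n-1}}(f)$. Let $\rho_j$ denote an error of size
\[
\eta(\theta+\kappa)|J_j|M+C\kappa\ell(\Delta_j+\Delta_{j+1}),
\]
where $\Delta_j=0$ for blocks that are not interior. For the $O(1)$ blocks near the ends, $\rho_j$ also includes a term $o(M)$. Equations (\ref{slide})--(\ref{droplet}) give
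\begin{equation}\label{first}
a_j-a_{j+1}\le(\theta-\kappa)L_ju_j+\rho_j .
\end{equation}

A second relation comes from the oddness of $f$. Let $E_j^*=\{\phi(x_j)<0<\phi(x_{j+1})\}$. Then $u_{j+1}-u_j=4\mu(f\,1_{E_j^*})$, and for an interior block, $\mu(E_j^*)=[1+o(1)]\kappa\ell/4$. The average of $\Pi_z$ over $x_j+1\le z\le x_{j+1}-1$ is supported on $E_j^*$. By (\ref{mass}), its density is at most $(1+\eta)/\mu(E_j^*)$. So it lies within $\eta$ of $\mu(\cdot\mid E_j^*)$.

By (\ref{slide}), (\ref{cost}), and the change of window, each $\Pi_z(f)$ in this average lies between $a_j-C(\theta+\kappa)\ell M$ and $a_{j+1}+C(\theta+\kappa)\ell M$. Therefore
\begin{equation}\label{second}
\kappa L_ja_j-\rho_j\le u_{j+1}-u_j\le\kappa L_ja_{j+1}+\rho_j .
\end{equation}
For blocks near the ends, (\ref{second}) is immediate from (\ref{local}).

At $z=-\ell_0$ the wall has left the interval, and $U_z=o(\eps)$. So $\Pi_z$ is within $o(1)$ of $\mu(\cdot\mid\phi(0)>0)$. Sliding the wall between $-\ell_0$ and $0$ costs $o(M)$. The other end is similar, and we get the boundary conditions
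\[
u_0-a_0\le o(M),\qquad u_n+a_n\le o(M).
\]
Combining (\ref{first}) and (\ref{second}) yields
\begin{align*}
(1+\kappa L_j)(u_j+a_j)&\le u_{j+1}+a_{j+1}+\theta L_ju_j+C\rho_j,\\
(1+\kappa L_j)(u_{j+1}-a_{j+1})&\le u_j-a_j+\theta L_ju_j+C\rho_j .
\end{align*}
Iterate the first inequality from the right end and the second from the left, and add the results. Since $\kappa\ell\to0$, the factors $(1+\kappa L_j)^{-1}$ build up the kernel of $K$. The errors sum to $\eta M$, by (\ref{average}) and the bound $(\theta+\kappa)\min(L,1/\kappa)\le C$. As $u$ varies by $o(M)$ within a block, we conclude that
\begin{equation}\label{final}
2u\le\theta Ku+\eta M\qquad\text{on }[0,L].
\end{equation}

Fix a large constant $\Lambda$. If $\kappa L\le\Lambda$, then $\chi_0$ is bounded below by a positive constant depending only on $\Lambda$. Evaluating (\ref{final}) at the maximum of $u/\chi_0$ gives $\theta\|K\|\ge2-\eta$. If $\kappa L>\Lambda$, evaluate it at the maximum of $u$, and use
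\[
K1\le2/\kappa\le(1+\pi^2/\Lambda^2)\|K\| .
\]
Now let $\eps\to0$, then $k\to0$, then $\Lambda\to\infty$. Together with (\ref{upper}), this proves (\ref{goal}), and hence (\ref{main}) for finite $L$.

The estimates are uniform in $L$. By (\ref{compare}), $\mu$ on a centered interval converges locally to $\PP$ as $L\to\infty$. So the lower bound on (\ref{gap}) carries over to the line. The upper bound holds there with the same trial functions. This completes the proof.

When $\kappa L\to0$, the result determines the reversal rate. The field then has no zero with probability $1-o(1)$. So $g=G_\chi/\int\chi$ agrees with the sign of the total magnetization, up to $o(1)$ in $L^2(\mu)$. Its Rayleigh quotient is $(1+\eta)\lambda$, while its spectral measure is supported on $[\lambda,\infty)$. Hence $\|P_{t/\lambda}g-e^{-t}g\|\le\eta$. By the Markov property, the stationary sign process converges, in finite-dimensional distributions on the time scale $1/\lambda$, to a two-state chain. Its reversal rate is
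\begin{equation}
\Gamma=\frac\lambda2\sim\frac{D\kappa}{L}\sim\frac6L\left(\frac{\sqrt2\,\eps}{\pi}\right)^{1/2}e^{-\sigma/\eps}.
\end{equation}
In contrast to the Kramers prefactor, which is independent of $\eps$ and decays exponentially with $L$, this prefactor scales as $\sqrt\eps/L$.

Some cases remain open. Our proof does not cover diverging lengths of order $\ln(1/\eps)$ or less, where the attraction between the wall and the ends should matter. Nor does it treat Dirichlet or periodic boundary conditions, or give a rate for the $o(1)$ in (\ref{main}).

In summary, the bifurcation found in Ref.~\cite{MS} is not the last change of activation regime as the interval lengthens. Beyond a logarithmic length, reversal is limited by the diffusion of one wall, and the rate is non-Arrhenius. Beyond the exponentially large length $1/\kappa$, the rate stops depending on $L$. It is then Arrhenius again, with the barrier of a wall pair and the prefactor $48/\pi$.

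\begin{thebibliography}{99}
\bibitem{MS} R.~S. Maier and D.~L. Stein, Phys. Rev. Lett. {\bf 87}, 270601 (2001).
\bibitem{BG} N. Berglund and B. Gentz, J. Phys. A {\bf 42}, 052001 (2009); Electron. J. Probab. {\bf 18}, no.~24 (2013).
\bibitem{Barret} F. Barret, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 51}, 129 (2015).
\bibitem{BDG} M. Brooks and G. Di Ges\`u, arXiv:1911.03187 (2019); arXiv:2606.16083 (2026).
\bibitem{RBS} J. Rolland, F. Bouchet, and E. Simonnet, J. Stat. Phys. {\bf 162}, 277 (2016).
\bibitem{BC} M. B\"uttiker and T. Christen, Phys. Rev. Lett. {\bf 75}, 1895 (1995).
\bibitem{HL} S. Habib and G. Lythe, Phys. Rev. Lett. {\bf 84}, 1070 (2000).
\bibitem{Glauber} R.~J. Glauber, J. Math. Phys. {\bf 4}, 294 (1963).
\bibitem{wall} T. Funaki, Probab. Theory Relat. Fields {\bf 102}, 221 (1995); S. Brassesco, A. De Masi, and E. Presutti, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 31}, 81 (1995).
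\bibitem{OWW} F. Otto, H. Weber, and M.~G. Westdickenberg, arXiv:1301.0408 (2013).
\bibitem{BBD} L. Bertini, P. Butt\`a, and G. Di Ges\`u, arXiv:2407.02225 (2024).
\bibitem{Nacu} \c{S}. Nacu, Probab. Theory Relat. Fields {\bf 127}, 177 (2003).
\bibitem{PW} Y. Peres and P. Winkler, Commun. Math. Phys. {\bf 323}, 1007 (2013).
\bibitem{SSF} D.~J. Scalapino, M. Sears, and R.~A. Ferrell, Phys. Rev. B {\bf 6}, 3409 (1972).
\bibitem{semi} E.~M. Harrell, Commun. Math. Phys. {\bf 75}, 239 (1980); B. Simon, Ann. Inst. H. Poincar\'e A {\bf 38}, 295 (1983); B. Helffer and J. Sj\"ostrand, Commun. Partial Differ. Equ. {\bf 9}, 337 (1984). The constant in (\ref{kappa}) comes from $E_1-E_0\sim2\eps^2\psi(0)\psi'(0)$, with the one-well WKB function $\psi(a)=(\sqrt2/\pi\eps)^{1/4}\,2(1+a)^{-1}\exp[-(1-a)^2(a+2)/(3\sqrt2\,\eps)]$.
\bibitem{reg} S. Cerrai, {\em Second Order PDE's in Finite and Infinite Dimension} (Springer, 2001); F.-Y. Wang, {\em Harnack Inequalities for Stochastic Partial Differential Equations} (Springer, 2013).
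\bibitem{FKG} C.~M. Fortuin, P.~W. Kasteleyn, and J. Ginibre, Commun. Math. Phys. {\bf 22}, 89 (1971); R. Holley, {\em ibid.} {\bf 36}, 227 (1974).
\bibitem{Funaki83} T. Funaki, Nagoya Math. J. {\bf 89}, 129 (1983).
\end{thebibliography}

\end{document}
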